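\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,framed,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1. }\em}{\smallskip}

\newcommand{\bits}{\{0,1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VBP}{\mathsf{VBP}}
\newcommand{\VNP}{\mathsf{VNP}}
\newcommand{\SAC}{\mathsf{SAC}}
\newcommand{\TIME}{\mathsf{TIME}}
\newcommand{\SPACE}{\mathsf{SPACE}}
\newcommand{\TE}{\textsc{Tree Evaluation}}
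\newcommand{\WTE}{\textsc{Weighted Tree Evaluation}}
\newcommand{\Visit}{\textsc{Visit}}

\title{Simulating Recursion With a Square-Root Stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every polynomial of degree $d$ with an arithmetic circuit of size $s$ has an algebraic branching program, and hence a determinantal representation, of size $(sd)^{O(\sqrt{\log d})}$. The previous exponent, $O(\log d)$, goes back to Hyafil and Valiant in 1979, and it is optimal for monotone simulations. On the Boolean side, every context-free language is recognized by an unbounded-error probabilistic machine in polynomial time and $O(\log^{3/2}n)$ space.

Both results come from an algorithm for the nondeterministic form of Tree Evaluation. In that setting a value cannot be discarded and recomputed, as it is in the algorithm of Cook and Mertz and in Williams's square-root-space simulation of time. We replace a stack of $h$ values of $b$ bits each by three integer partitions that occupy $O(b\sqrt h)$ bits. A commutator identity makes all incorrect pops cancel.
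\end{abstract}

\section{Introduction}

How much memory does recursion need? A procedure that recurses to depth $h$ and keeps $b$ bits in each frame is normally run with a stack of $hb$ bits. Some of the oldest simulations in complexity theory are this bound in another form. With $h,b=O(\log n)$, it gives the $O(\log^2 n)$-space algorithm for context-free languages~\cite{LSH65}. It also gives the simulation of arithmetic circuits of polynomial size and degree by branching programs and determinants of size $n^{O(\log n)}$~\cite{Hya79,Val79,VSBR83}. (The logarithm of the size of a branching program is the algebraic counterpart of space.)

Cook and Mertz~\cite{CM24} showed that most of the stack is unnecessary for the \TE{} problem, and Williams~\cite{Wil25} used their algorithm to prove $\TIME[t]\subseteq\SPACE[\sqrt{t\log t}]$. This method forgets a value and later computes it again, so every call must return the same value each time it is made. A call that guesses its answer, or sums over all possible answers, cannot be repeated in that way. The two simulations above involve calls of this second kind, and to our knowledge neither exponent has been improved.

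In this paper we reduce the cost of such recursion from $hb$ to about $b\sqrt h$. The main consequence is algebraic.

\begin{theorem}\label{thm:main}
Over every field, a polynomial of degree $d\ge2$ that has an arithmetic circuit of size $s$ has an algebraic branching program of size $(sd)^{O(\sqrt{\log d})}$.
\end{theorem}

There was reason to think that the old bound $(sd)^{O(\log d)}$ was the truth. Hrube\v{s} and Yehudayoff~\cite{HY16} proved that some polynomials with polynomial-size monotone circuits need monotone branching programs of size $n^{\Omega(\log n)}$. For noncommuting variables, Nisan~\cite{Nis91} proved an exponential gap. An improvement therefore has to use both cancellation and commutativity, and ours does.

Theorem~\ref{thm:main} narrows the gap between Valiant's class $\VP$ and the class $\VBP$, for which the determinant is complete. It also lowers the bound one must prove in the permanent versus determinant problem in order to separate $\VP$ from $\VNP$.

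\begin{corollary}\label{cor:det}
Every family in $\VP$ can be written as determinants of $n^{O(\sqrt{\log n})}$-dimensional matrices of affine linear forms. In particular, if the $n\times n$ permanent requires determinants of dimension $n^{\omega(\sqrt{\log n})}$, then $\VP\ne\VNP$.
\end{corollary}

The theorem rests on a space bound for a problem we call \WTE{}. The input is a binary tree of height at most $h$. Each leaf $v$ has a table $w_v(x)$ and each inner node $v$ has a table $w_v(x,y,z)$, where $x,y,z\in\bits^b$ and the entries lie in a commutative ring. Put $\val_v=w_v$ at the leaves. At an inner node with children $v0$ and $v1$, put
\begin{equation}\label{eq:val}
\val_v(x)=\sum_{y,z\in\bits^b}w_v(x,y,z)\,\val_{v0}(y)\,\val_{v1}(z).
\end{equation}
The \emph{value} of the instance is $\sum_x\val_{\mathrm{root}}(x)$. Ordinary \TE{} is the case where every $\val_v$ is the indicator of one string. We compute the value with a \emph{weighted program}: a nondeterministic algorithm whose paths are weighted by signs and table entries, and whose output is the sum of these weights (see Section~\ref{sec:prelim}).

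\begin{theorem}\label{thm:tree}
For $b\ge2$ and $h\ge1$, a weighted program solves \WTE{} in $O(b\sqrt h+h\log b)$ space and $2^h\cdot\poly(b,h)$ time.
\end{theorem}

The program is uniform, so it also applies to languages. Recall that $\mathsf{LOGCFL}=\SAC^1$ contains the context-free languages.

\begin{corollary}\label{cor:cfl}
Every language in $\mathsf{LOGCFL}$ is recognized by an unbounded-error probabilistic machine in polynomial time and $O(\log^{3/2}n)$ space. For $k\ge2$, every language in $\SAC^k$ is recognized by such a machine in $O(\log^k n\cdot\log\log n)$ space.
\end{corollary}

The stack-based bounds are $O(\log^2n)$ and $O(\log^{k+1}n)$, respectively.

Williams asked whether his simulation admits a time-space tradeoff, with time $2^{\tilde O(t^\eps)}$ and space $\tilde O(t^{1-\eps})$. The obstacle he identified is the exponential cost of evaluating low-degree extensions. Our program evaluates none. It yields a tradeoff for \emph{counting machines}, which are nondeterministic machines whose paths output $+1$, $-1$ or $0$ and whose result is the sum.

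\begin{corollary}\label{cor:tradeoff}
Let $t(n)=n^c$ for an integer $c\ge1$, and let $\eps\in(0,2/3)$ be rational. The characteristic function of every language in $\TIME[t]$ is computed by a counting machine in $2^{O(t^\eps)}$ time and $O(t^{1-\eps/2})$ space.
\end{corollary}

\begin{remark}[What is not proved]
All of these results use cancellation among computation paths. We do not improve the exponent $1/2$ of~\cite{Wil25} or any other deterministic space bound, and the tradeoff question remains open for deterministic machines. Returning to a deterministic machine by repeated squaring costs more than Theorem~\ref{thm:tree} saves.
\end{remark}

\subsection{Intuition}

Suppose we keep the pending values as a \emph{multiset} instead of a stack. A multiset is a monomial in variables $\xi_y$. We push $y$ by multiplying by $\xi_y$, and we pop $z$ by differentiating in $\xi_z$. Of course, the pop may remove some older element rather than the one just pushed. The error is exactly what we would get by popping \emph{before} pushing:
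\[
\frac{\partial}{\partial\xi_z}\cdot\xi_y-\xi_y\cdot\frac{\partial}{\partial\xi_z}=\delta_{y,z}\cdot\Id .
\]
The difference of the two orders thus checks that $y=z$ and leaves the multiset unchanged, whatever it held. A real stack cannot be popped before it is pushed. But \eqref{eq:val} is a commutative product, so a child may be evaluated either before or after its parent's table is consulted. A nondeterministic program can try both orders, with opposite signs.

Multisets save space only when $b$ is tiny, since there are $2^b$ different things to store. We would rather push the $b$ bits of $y$ as separate particles, of only $2b$ different kinds. Used naively, this needs an independent choice of order for each bit, and the tree offers just one choice per edge.

The remedy is to give each particle an integer \emph{level}, and to sum over all ways of choosing $b$ levels with a prescribed total $j$. As functions of $j$, the two orders then give the two Laurent expansions of one rational function. The order of its poles is at most the number of positions in which $y$ and $z$ agree. A finite difference of order $b-1$ in $j$ removes every pole of order less than $b$, and what remains is $\delta_{y,z}$.

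Only totals with $|j|\le b$ are needed, so $h$ nested calls build up a total level of $O(bh)$. A collection of particles of $O(b)$ kinds with that total level is a partition of an integer $O(b^2h)$. There are only $2^{O(b\sqrt h)}$ such partitions.

\paragraph{Organization.} Section~\ref{sec:prelim} fixes the models and reviews earlier work. Section~\ref{sec:main} starts with the multiset algorithm as a warm-up, and then proves Theorems~\ref{thm:tree} and~\ref{thm:main}. Section~\ref{sec:cons} derives the corollaries, and Section~\ref{sec:disc} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We write $[X,Y]=XY-YX$, and $\delta_{y,z}$ is $1$ if $y=z$ and $0$ otherwise. Operators act on the left, so in $XY$ the operator $Y$ is applied first. Tree nodes have zero or two children, and are named by their paths from the root.

\paragraph{Circuits and Branching Programs.} An arithmetic circuit has inputs labeled by variables or constants, and sum and product gates of fan-in two. Its size is the number of gates, including inputs. In a \emph{semi-unbounded} circuit, a sum gate may instead compute a linear combination of any number of gates. We need the following form of depth reduction, whose proof is recalled in Appendix~\ref{app}.

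\begin{theorem}[\cite{VSBR83}]\label{thm:vsbr}
A polynomial of degree $d\ge2$ with a circuit of size $s$ has a semi-unbounded circuit of size $\poly(s,d)$ and depth $O(\log d)$.
\end{theorem}

An \emph{algebraic branching program} is a directed acyclic graph with a source and a sink, whose edges are labeled by affine linear forms. It computes the sum, over all source-to-sink paths, of the product of the labels on the path. Its size is the number of vertices. A polynomial with a branching program of size $S$ is the determinant of an $O(S)$-dimensional matrix of affine linear forms~\cite{Val79,MP08}.

\paragraph{Weighted Programs.} A weighted program is a nondeterministic algorithm all of whose paths halt. Each path carries a \emph{weight}, initially $1$, which the program cannot read and does not store. Besides ordinary steps, the program may guess a bit, ask whether a node is a leaf, abort, or multiply the weight by $-1$ or by a table entry that it names. Its output is the sum of the weights of the paths that do not abort. Time and space are maxima over all paths. A number in a given range is guessed by guessing its bits and aborting if it is out of range.

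\begin{lemma}\label{lem:models}
Consider a weighted program that uses space $S$ and time $T$ on a given tree.
\begin{enumerate}
\item If the table entries are affine linear forms, then its output has an algebraic branching program of size $2^{O(S)}$.
\item Suppose the entries are in $\bits$, and that entries and leaf queries can be computed in space $S'$ and time $T'$. Then a counting machine computes the output in space $O(S+S')$ and time $T\cdot\poly(S,T')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, take the graph of reachable configurations, and label each transition by the factor it contributes to the weight. Join the configurations that halt without aborting to a new sink, by edges labeled $1$. The graph is acyclic because all paths halt. For the second part, keep the sign of the weight in one bit, and output $0$ on an abort or a zero entry.
\end{proof}

\paragraph{Storing Partitions.} A partition of $P$ is a multiset of positive integers with sum $P$. It is classical that there are $2^{O(\sqrt P)}$ of them. We need an encoding that is easy to update.

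\begin{lemma}\label{lem:partition}
Partitions of integers at most $P$ can be stored in $O(\sqrt P)$ bits, so that the multiplicity of any part up to $P$ can be read, incremented or decremented in $O(\sqrt P)$ space and $\poly(P)$ time.
\end{lemma}

\begin{proof}
Let $p_1<\cdots<p_r$ be the distinct parts, with multiplicities $m_1,\ldots,m_r$. Put $p_0=0$ and $g_i=p_i-p_{i-1}$. Store $g_1,m_1,\ldots,g_r,m_r$ in binary, with separators. Each operation is a scan of this list.

To bound its length, note that $\sum_i i\,m_i\le P$ and $\sum_i(r+1-i)g_i=\sum_i p_i\le P$. Suppose that positive integers $a_1,\ldots,a_r$ satisfy $\sum_i i\,a_i\le P$. Then $r\le\sqrt{2P}$, and the AM--GM inequality gives $r!\prod_i a_i\le(P/r)^r$. Since $r!\ge(r/e)^r$,
\[
\sum_i\ln a_i\le 2r\ln\frac{\sqrt{eP}}{r}\le2\sqrt{eP}.
\]
Apply this to the multiplicities, and to the gaps in reverse order.
\end{proof}

\subsection{More Related Work}

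\TE{} was introduced in~\cite{CMW12}, and Cook and Mertz~\cite{CM24} solve its binary case in $O(b+h\log b)$ space. Their algorithm belongs to a line of work that computes with commutators and with memory whose contents are arbitrary~\cite{Bar89,BC92,BCK14}. We inherit both ideas. Since~\cite{Wil25}, this line has produced a direct algorithm for circuit evaluation~\cite{Sha26} and a connection with matching vectors~\cite{HPR26}, and the space exponent for one-tape machines has been lowered to $2/5$~\cite{Ope26b}. These results concern deterministic computations.

The closest work on nondeterministic computations is the pair of preprints announcing a refutation of the Exponential Time Hypothesis~\cite{Ope26a,Ant26}. They contract general tensor networks with a saving of about $\sqrt{\log n}$ in the exponent. This has been used to simulate nondeterministic time $t$ in time $2^{O(t/\sqrt{\log t})}$~\cite{SS26} and, following Cruz, in space $O(t/\sqrt{\log t})$~\cite{BD26}. We know the two preprints only through such later accounts. As described in~\cite{BD26}, the method of~\cite{Ant26} writes two equality tests on $m$-bit strings as a sum of terms that are best contracted in different ways, and it builds these terms from partitions of integers $O(m^2)$. Summing over contraction orders, and exploiting the square-root growth of partition numbers, are thus ideas already present there. That method reduces the cuts of a dense network. A tree has small cuts to begin with, and our task is to lay it out along a line. We use no result of those papers.

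We claim no novelty for the identity in Lemma~\ref{lem:identity}. It is an instance of the commutator formula for vertex algebras~\cite{Bor86,Kac98}, applied to the free $\beta\gamma$ system, and it may be close to the operator lemmas of~\cite{Ant26}. Similar matrix identities arise in Hurwitz's sum-of-squares problem, where Hrube\v{s}~\cite{Hru24} obtained subquadratic bounds and applied them to noncommutative circuits. Our contribution is to nest such an identity along a tree in three shared registers, and to draw the resulting simulations.

\section{A More Space-Efficient Simulation of Recursion}\label{sec:main}

Fix an instance of \WTE{} over a commutative ring $R$. Our programs have three registers, numbered by $\Z/3$, and each register holds a monomial. Assign registers to nodes by
\[
\kappa(\mathrm{root})=0,\qquad\kappa(v0)=\kappa(v)+1,\qquad\kappa(v1)=\kappa(v)+2 .
\]
A node and its two children then have three different registers.

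The triples of monomials form a basis of a polynomial ring over $R$, in three disjoint copies of the variables. If $X$ is an operator on polynomials in one copy, then $X\langle c\rangle$ denotes $X$ acting on copy $c$. Operators acting on different copies commute.

A piece of code \emph{implements} an $R$-linear operator $X$ if, for all register contents $\mu$ and $\nu$, the total weight of its paths from $\mu$ to $\nu$ is the coefficient of $\nu$ in $X\mu$. Running two pieces of code in sequence implements the product of their operators, and guessing between them implements the sum. Multiplication by a variable is implemented by incrementing an exponent. To implement a partial derivative when the exponent is $e$, we abort if $e=0$. Otherwise we guess and discard a number in $\{1,\ldots,e\}$, and decrement the exponent.

\subsection{A Warm-up Result}

The multiset algorithm is useful only for very short strings, but it already separates the cost of the height from the cost of the values.

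\begin{theorem}\label{thm:warmup}
For $h\ge2$, a weighted program solves \WTE{} in $O(2^b\log h+h)$ space.
\end{theorem}

\begin{proof}
Use variables $\xi_y$ for $y\in\bits^b$. Let $A_y=\partial/\partial\xi_y$, and let $B_z$ be multiplication by $\xi_z$, so that $[A_y,B_z]=\delta_{y,z}\Id$. Define
\[
O_v=\sum_x\val_v(x)\,A_x\langle\kappa(v)\rangle,\qquad
L_v=\sum_{x,y,z}w_v(x,y,z)\,A_x\langle\kappa(v)\rangle\,B_y\langle\kappa(v0)\rangle\,B_z\langle\kappa(v1)\rangle,
\]
the latter for inner nodes. At the root, replace $A_x$ by $\Id$ in both formulas. Taking the commutator of $O_{v1}$ with $L_v$ replaces each $B_z$ by the scalar $\val_{v1}(z)$. Doing the same with $O_{v0}$ and using \eqref{eq:val}, we get
\[
O_v=[O_{v0},[O_{v1},L_v]]=O_{v0}O_{v1}L_v-O_{v0}L_vO_{v1}-O_{v1}L_vO_{v0}+L_vO_{v1}O_{v0}.
\]
To implement $O_v$, guess one of the four terms and implement its factors in turn. The operator $L_v$ needs no recursion: guess $x,y,z$, multiply the weight by $w_v(x,y,z)$, update the registers, and forget $x,y,z$. The operator $O_v$ at a leaf is handled in the same way. Since $O_{\mathrm{root}}$ is the value of the instance times $\Id$, running its code from the monomials $(1,1,1)$ outputs that value.

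A recursive call has to remember only which term was guessed and which factor is being run. By induction, a completed call at a non-root node $v$ lowers the degree of register $\kappa(v)$ by one and preserves the other two degrees. Each active call has therefore changed the degrees by $O(1)$, and all exponents are $O(h)$.
\end{proof}

\subsection{The Main Result}

\begin{reminder}{Theorem~\ref{thm:tree}}
For $b\ge2$ and $h\ge1$, a weighted program solves \WTE{} in $O(b\sqrt h+h\log b)$ space and $2^h\cdot\poly(b,h)$ time.
\end{reminder}

We keep the recursion from the warm-up and change the operators.

\paragraph{The Registers.} There is a variable $\xi_{i,a,k}$ for each position $i\in\{1,\ldots,b\}$, each bit $a$, and each odd integer $k$, positive or negative. The \emph{load} of $\xi_{i,a,k}$ is $|k|$. The load of a monomial is the sum of the loads of its variables, counted with multiplicity. Define
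\[
\alpha_{i,a,k}=\begin{cases}\xi_{i,a,k}&k>0,\\ \partial/\partial\xi_{i,a,k}&k<0,\end{cases}
\qquad\qquad
\beta_{i,a,k}=\begin{cases}-\partial/\partial\xi_{i,a,k}&k>0,\\ \xi_{i,a,k}&k<0,\end{cases}
\]
where a variable stands for multiplication by it. Whenever the result is nonzero, $\alpha_{i,a,k}$ changes the load of a monomial by $k$, and $\beta_{i,a,k}$ changes it by $-k$.

For $y,z\in\bits^b$ and an integer $j$, let
\begin{equation}\label{eq:AB}
A_y^j=\sum_{k_1+\cdots+k_b=j}\ \prod_{i=1}^b\alpha_{i,y_i,k_i},
\qquad\qquad
B_z^j=\sum_{k_1+\cdots+k_b=j}\ \prod_{i=1}^b\beta_{i,z_i,k_i},
\end{equation}
where the $k_i$ range over the odd integers and the superscript $j$ is an index. The factors in each product involve different variables, so they commute.

Suppose that a term of either sum does not annihilate a monomial of load $\ell$. The variables it differentiates must occur in the monomial, so their loads add up to at most $\ell$. The loads of the variables it multiplies by then add up to at most $\ell+|j|$. Hence
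\begin{equation}\label{eq:finite}
|k_1|+\cdots+|k_b|\le2\ell+|j| .
\end{equation}
Only finitely many terms contribute, so the operators are well defined. The operator $A_y^j$ changes the load by exactly $j$, and $B_z^j$ changes it by exactly $-j$.

\paragraph{The Commutator Identity.} For $r=0,\ldots,b-1$, put
\[
\gamma_r=(-1)^r\binom{b-1}{r},\qquad j(r)=2r-b+2 .
\]
Note that $|j(r)|\le b$.

\begin{lemma}\label{lem:identity}
For all $y,z\in\bits^b$,
\[
\sum_{r=0}^{b-1}\gamma_r\,\bigl[A_y^{j(r)},B_z^{j(r)}\bigr]=\delta_{y,z}\cdot\Id .
\]
\end{lemma}

\begin{proof}
It suffices to work over $\Z$. Fix monomials $\mu$ and $\nu$, and write $(\nu|X|\mu)$ for the coefficient of $\nu$ in $X\mu$. Both sides of the identity preserve load, so we may assume that $\mu$ and $\nu$ have equal loads.

Factor $\mu=\mu_1\cdots\mu_b$ and $\nu=\nu_1\cdots\nu_b$ according to the first index of the variables. For each $i$, define formal series in an indeterminate $u$:
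\[
p_i=\sum_{k,l}(\nu_i|\,\alpha_{i,y_i,k}\,\beta_{i,z_i,l}\,|\mu_i)\,u^k,
\qquad
q_i=\sum_{k,l}(\nu_i|\,\beta_{i,z_i,l}\,\alpha_{i,y_i,k}\,|\mu_i)\,u^k .
\]
In a nonzero term, $k-l$ is the load of $\nu_i$ minus the load of $\mu_i$. So at most one $l$ contributes for each $k$.

We first compare $p_i$ with $q_i$. Let $N_{k,l}$ be the product of $\alpha_{i,y_i,k}$ and $\beta_{i,z_i,l}$, ordered so that derivatives are applied before multiplications. The two operators fail to commute only when they involve the same variable. The product rule gives
\begin{align*}
\alpha_{i,y_i,k}\,\beta_{i,z_i,l}&=N_{k,l}+\Id&&\text{if $y_i=z_i$ and $k=l<0$},\\
\beta_{i,z_i,l}\,\alpha_{i,y_i,k}&=N_{k,l}-\Id&&\text{if $y_i=z_i$ and $k=l>0$},
\end{align*}
and in all other cases the product equals $N_{k,l}$. If $(\nu_i|N_{k,l}|\mu_i)\ne0$, then $\xi_{i,y_i,k}$ divides $\nu_i$ (when $k>0$) or $\mu_i$ (when $k<0$). Therefore $n_i=\sum_{k,l}(\nu_i|N_{k,l}|\mu_i)\,u^k$ has finitely many terms. Setting
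\[
e_i=\delta_{y_i,z_i}\,\delta_{\mu_i,\nu_i},\qquad
G_-=u^{-1}+u^{-3}+u^{-5}+\cdots,\qquad
G_+=-(u+u^3+u^5+\cdots),
\]
we have
\[
p_i=n_i+e_iG_-\qquad\text{and}\qquad q_i=n_i+e_iG_+ .
\]
In particular, the $p_i$ lie in the ring $\Z((u^{-1}))$ of Laurent series in $u^{-1}$, and the $q_i$ lie in $\Z((u))$.

Next, expand the two products of operators using \eqref{eq:AB}. Since $\mu$ and $\nu$ have equal loads, the condition $\sum_il_i=j$ follows from $\sum_ik_i=j$ in every nonzero term. Thus
\begin{equation}\label{eq:coeff}
\begin{aligned}
(\nu|A_y^jB_z^j|\mu)&=\text{the coefficient of $u^j$ in }p_1\cdots p_b,\\
(\nu|B_z^jA_y^j|\mu)&=\text{the coefficient of $u^j$ in }q_1\cdots q_b.
\end{aligned}
\end{equation}

Finally, let $\theta=u-u^{-1}$. Then $\theta G_-=1$ and $\theta G_+=1$. Multiplying out, we get
\[
\theta^{b-1}p_1\cdots p_b=D+e\,G_-
\qquad\text{and}\qquad
\theta^{b-1}q_1\cdots q_b=D+e\,G_+,
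\]
where $e=e_1\cdots e_b=\delta_{y,z}\delta_{\mu,\nu}$, and
\[
D=\sum_{I\subsetneq\{1,\ldots,b\}}\theta^{\,b-1-|I|}\prod_{i\in I}e_i\prod_{i\notin I}n_i
\]
is the same Laurent polynomial in both equations. The coefficient of $u^1$ is $0$ in $G_-$ and $-1$ in $G_+$. So the coefficient of $u^1$ in the first equation exceeds that in the second by exactly $e$.

On the other hand, $\theta^{b-1}=\sum_r\gamma_ru^{b-1-2r}$. The coefficient of $u^1$ in $\theta^{b-1}F$ is therefore the sum over $r$ of $\gamma_r$ times the coefficient of $u^{j(r)}$ in $F$. By \eqref{eq:coeff},
\[
\sum_r\gamma_r\,\bigl(\nu\big|[A_y^{j(r)},B_z^{j(r)}]\big|\mu\bigr)=e=\delta_{y,z}\delta_{\mu,\nu}.\qedhere
\]
\end{proof}

\paragraph{The Operators at the Nodes.} For a node $v$ and integers $j,j_0,j_1$, define
\begin{align*}
O_v^j&=\sum_x\val_v(x)\,A_x^j\langle\kappa(v)\rangle,\\
L_v^{j,j_0,j_1}&=\sum_{x,y,z}w_v(x,y,z)\,A_x^j\langle\kappa(v)\rangle\,B_y^{j_0}\langle\kappa(v0)\rangle\,B_z^{j_1}\langle\kappa(v1)\rangle,
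\end{align*}
the latter for inner nodes. At the root we again replace $A_x^j$ by $\Id$, so that $O_{\mathrm{root}}^j$ is the value of the instance times $\Id$.

\begin{lemma}\label{lem:recursion}
For every inner node $v$ and every $j$,
\[
O_v^j=\sum_{r_0,r_1=0}^{b-1}\gamma_{r_0}\gamma_{r_1}
\Bigl[O_{v0}^{j(r_0)},\bigl[O_{v1}^{j(r_1)},\,L_v^{j,j(r_0),j(r_1)}\bigr]\Bigr].
\]
\end{lemma}

\begin{proof}
The operator $O_{v1}^{j(r_1)}$ acts only on register $\kappa(v1)$. It therefore commutes with the first two operators in each summand of $L_v^{j,j(r_0),j(r_1)}$. For the third, Lemma~\ref{lem:identity} gives
\[
\sum_{r_1}\gamma_{r_1}\bigl[O_{v1}^{j(r_1)},B_z^{j(r_1)}\langle\kappa(v1)\rangle\bigr]
=\sum_{z'}\val_{v1}(z')\,\delta_{z',z}\cdot\Id=\val_{v1}(z)\cdot\Id .
\]
So the inner commutator, summed over $r_1$ with coefficients $\gamma_{r_1}$, equals
\[
\sum_{x,y,z}w_v(x,y,z)\,\val_{v1}(z)\,A_x^j\langle\kappa(v)\rangle\,B_y^{j(r_0)}\langle\kappa(v0)\rangle .
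\]
In the same way, the outer commutator summed over $r_0$ replaces $B_y^{j(r_0)}\langle\kappa(v0)\rangle$ by $\val_{v0}(y)$. By \eqref{eq:val}, the result is $O_v^j$.
\end{proof}

\paragraph{The Program.} We implement $A_x^j$, for $|j|\le b$, directly from \eqref{eq:AB}. Let $\ell$ be the current load of the register. For $i=1,\ldots,b$ in turn, guess an odd $k_i$ with $|k_i|\le2\ell+b$. Abort if $|k_1|+\cdots+|k_i|>2\ell+b$, and otherwise apply $\alpha_{i,x_i,k_i}$. At the end, abort unless $k_1+\cdots+k_b=j$. By \eqref{eq:finite}, no nonzero term is lost. We store the two running sums rather than the list of the $k_i$, and the load never exceeds $3\ell+b$. The operators $B_z^j$ are implemented in the same way.

The program sets the registers to $(1,1,1)$ and calls $\Visit(\mathrm{root},0)$, defined as follows. At the root, the application of $A_x^j$ is skipped.

\begin{framed}
\noindent$\Visit(v,j)$:
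\begin{enumerate}
\item If $v$ is a leaf, guess $x\in\bits^b$, multiply the weight by $w_v(x)$, apply $A_x^j$ to register $\kappa(v)$, erase $x$, and return.
\item For each $c\in\bits$, guess $b-1$ bits and keep only the number $r_c$ of ones among them. Multiply the weight by $(-1)^{r_0+r_1}$.
\item Guess a set $E\subseteq\bits$ of \emph{early} children, and multiply the weight by $(-1)^{|E|}$.
\item For each $c\in E$, call $\Visit(vc,j(r_c))$.
\item Guess $x,y,z\in\bits^b$, and multiply the weight by $w_v(x,y,z)$. Apply $A_x^j$ to register $\kappa(v)$, apply $B_y^{j(r_0)}$ to register $\kappa(v0)$, and apply $B_z^{j(r_1)}$ to register $\kappa(v1)$. Erase $x,y,z$.
\item For each $c\notin E$, call $\Visit(vc,j(r_c))$.
\end{enumerate}
\end{framed}

\begin{claim}\label{claim:correct}
For $|j|\le b$, the call $\Visit(v,j)$ implements $O_v^j$.
\end{claim}

\begin{proof}
We use induction on the height of $v$. For a leaf, step 1 is the definition of $O_v^j$. For an inner node, step 2 produces the pair $(r_0,r_1)$ with total weight $\gamma_{r_0}\gamma_{r_1}$, and step 5 implements $L=L_v^{j,j(r_0),j(r_1)}$. By induction, the recursive calls implement $X_0=O_{v0}^{j(r_0)}$ and $X_1=O_{v1}^{j(r_1)}$, whatever the registers hold. These two operators act on different registers, so they commute. The four choices of $E$ therefore contribute
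\[
X_0X_1L-X_0LX_1-X_1LX_0+LX_1X_0=[X_0,[X_1,L]],
\]
and Lemma~\ref{lem:recursion} completes the induction.
\end{proof}

In particular, the output of the program is the value of the instance.

\paragraph{Space Complexity.} Claim~\ref{claim:correct} describes the sum of all paths. An individual call can scramble all three registers, and the damage disappears only in that sum. To bound the space, we need an invariant that holds on each path.

\begin{claim}\label{claim:load}
On every path on which a call $\Visit(v,j)$ at a non-root node returns, the call changes the load of register $\kappa(v)$ by exactly $j$, and leaves the other two loads unchanged.
\end{claim}

\begin{proof}
This is clear at a leaf. At an inner node, the call to child $vc$ changes the load of register $\kappa(vc)$ by $j(r_c)$ and no other load, by induction. Step 5 changes that same load by $-j(r_c)$, and changes the load of register $\kappa(v)$ by $j$.
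\end{proof}

Consider any moment at which no operator from \eqref{eq:AB} is in the middle of being applied. At most $h+1$ calls are active. Each has completed at most two calls to its children, and has itself applied at most three operators. By Claim~\ref{claim:load}, each of these five events changed the total load by at most $b$. So the total load is at most $5b(h+1)$. While an operator is being applied, the load is still $O(bh)$, by the bound $3\ell+b$ above.

Now number the variables $1,2,3,\ldots$ in order of nondecreasing load. There are $4b$ variables of each odd load, so a variable of load $|k|$ gets a number at most $4b|k|$. Replacing variables by their numbers turns a monomial of load $O(bh)$ into a partition of an integer $O(b^2h)$. By Lemma~\ref{lem:partition}, the three registers can be stored and updated in $O(b\sqrt h)$ space.

Each active call stores $r_0$, $r_1$, $E$ and its position in the code, which takes $O(\log b)$ bits. These frames determine the current node and its argument $j$. The strings $x,y,z$ and the running sums take $O(b+\log h)$ bits, and they are never held during a recursive call. The total space is $O(b\sqrt h+h\log b)$.

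Every path visits each node at most once, and spends $\poly(b,h)$ time there. The tree has fewer than $2^{h+1}$ nodes, which gives the time bound. This proves Theorem~\ref{thm:tree}.

\subsection{From Trees to Circuits}

A circuit becomes a weighted tree once we let the strings $x,y,z$ name its gates.

\begin{lemma}\label{lem:circuit}
Let $C$ be a semi-unbounded circuit with fewer than $2^b$ gates and depth at most $h\ge1$. Then the output of $C$ is the value of an instance of \WTE{} with $b$-bit strings on the complete binary tree of height $h$. Every table entry is $0$, $1$, an input label of $C$, or a coefficient of one of its sum gates.
\end{lemma}

\begin{proof}
Add an input gate $\mathbf 1$ labeled by the constant $1$, and name the gates by $b$-bit strings. At every leaf, let $w_v(x)$ be the label of $x$ if $x$ is an input gate, and $0$ otherwise. At every inner node, let
\[
w_v(x,y,z)=\begin{cases}
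\delta_{y,x'}\,\delta_{z,x''}&\text{if $x$ is the product of gates $x'$ and $x''$},\\
c_{x,y}\,\delta_{z,\mathbf 1}&\text{if $x$ is a sum gate, in which $y$ has coefficient $c_{x,y}$},\\
\delta_{y,x}\,\delta_{z,\mathbf 1}&\text{if $x$ is an input gate},\\
0&\text{if $x$ names no gate}.
\end{cases}
\]
Inputs have depth $0$. By induction on $\ell$, if $v$ has height $\ell$ and $x$ is a gate of depth at most $\ell$, then $\val_v(x)$ is the polynomial computed at $x$. It remains to set the root's entries to zero for every $x$ other than the output gate.
\end{proof}

\begin{reminder}{Theorem~\ref{thm:main}}
Over every field, a polynomial of degree $d\ge2$ that has an arithmetic circuit of size $s$ has an algebraic branching program of size $(sd)^{O(\sqrt{\log d})}$.
\end{reminder}

\begin{proof}
Theorem~\ref{thm:vsbr} and Lemma~\ref{lem:circuit} express the polynomial as the value of an instance with $b=\Theta(\log(sd))$ and $h=O(\log d)$. The table entries are variables and constants. Since $h=O(b)$, we have $h\log b=O(\sqrt h\cdot\sqrt b\log b)=O(b\sqrt h)$. Theorem~\ref{thm:tree} and the first part of Lemma~\ref{lem:models} give a branching program of size $2^{O(b\sqrt h)}=(sd)^{O(\sqrt{\log d})}$.
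\end{proof}

\subsection{On Possibly Removing the Square-Root Factor}

The factor $\sqrt h$ arises because the load grows with the depth of the recursion. An identity among matrices of fixed dimension would avoid this growth. In characteristic zero, a sum of commutators of finite matrices has trace zero, so we ask for a plus sign instead.

\begin{proposition}\label{prop:exact}
Fix a field and a constant $L$. Suppose that for every $b$ there are square matrices $A_y^r$ and $B_z^r$ of dimension $2^{O(b)}$, for $y,z\in\bits^b$ and $1\le r\le L$, such that
\[
\sum_{r=1}^L\bigl(A_y^rB_z^r+B_z^rA_y^r\bigr)=\delta_{y,z}\cdot\Id .
\]
Then $\VP=\VBP$ over that field.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:recursion} holds with the same proof if each commutator is replaced by $XY+YX$, each $\gamma_r$ by $1$, and each $j(r)$ by $r$. Let each register hold the index of a basis vector. To apply a matrix, guess the new index and multiply the weight by the corresponding entry, which becomes a constant in the branching program. Start from a fixed triple of indices, and keep the paths that return to it. The registers take $O(b)$ bits and each frame takes $O(1)$ bits, so the branching program has size $2^{O(b+h)}$. For a family in $\VP$ we have $b,h=O(\log n)$.
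\end{proof}

Clifford algebras satisfy this identity with $L=1$, but in dimension $2^{2^b}$. We do not know whether the hypothesis of Proposition~\ref{prop:exact} holds.

\section{Some Consequences}\label{sec:cons}

Corollary~\ref{cor:det} follows from Theorem~\ref{thm:main} by taking $s,d=\poly(n)$ and converting the branching program into a determinant. For its second sentence, note that the permanent is in $\VNP$, so it would be in $\VP$ if the two classes were equal.

\subsection{Context-Free Languages}

The class $\SAC^k$ consists of the languages with logspace-uniform Boolean circuits of polynomial size and depth $O(\log^kn)$. These circuits have literals as inputs, ANDs of fan-in two, and ORs of unbounded fan-in. Venkateswaran~\cite{Ven91} proved that $\SAC^1=\mathsf{LOGCFL}$. An unbounded-error machine recognizes a language if it accepts exactly the members with probability greater than $1/2$.

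\begin{reminder}{Corollary~\ref{cor:cfl}}
Every language in $\mathsf{LOGCFL}$ is recognized by an unbounded-error probabilistic machine in polynomial time and $O(\log^{3/2}n)$ space. For $k\ge2$, every language in $\SAC^k$ is recognized by such a machine in $O(\log^kn\cdot\log\log n)$ space.
\end{reminder}

\begin{proof}
Take an $\SAC^k$ circuit with $k\ge1$, and substitute the input bits. Read each OR as a sum and each AND as a product over $\Z$. The output $V$ is positive if the circuit accepts, and zero otherwise.

Lemma~\ref{lem:circuit} gives an instance with value $V$, with $b=O(\log n)$ and $h=O(\log^kn)$. Its entries are in $\bits$ and are computable in logarithmic space. By Theorem~\ref{thm:tree} and Lemma~\ref{lem:models}, a counting machine computes $V$ in some time $T=2^{O(\log^kn)}$ and in space
\[
O\bigl(\log^{1+k/2}n+\log^kn\cdot\log\log n\bigr).
\]
This is the claimed space bound, both for $k=1$ and for $k\ge2$.

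Now replace the guesses by coin tosses, and count them. When a path ends, toss further coins until $T$ have been used in all. If the further coins are all zero and the path's output is nonzero, accept exactly when that output is $+1$. In every other case, accept with probability $1/2$. The acceptance probability is $1/2+V/2^{T+1}$, and the counter takes $O(\log^kn)$ bits.
\end{proof}

\subsection{A Time-Space Tradeoff}

\begin{reminder}{Corollary~\ref{cor:tradeoff}}
Let $t(n)=n^c$ for an integer $c\ge1$, and let $\eps\in(0,2/3)$ be rational. The characteristic function of every language in $\TIME[t]$ is computed by a counting machine in $2^{O(t^\eps)}$ time and $O(t^{1-\eps/2})$ space.
\end{reminder}

\begin{proof}
We use the reduction of~\cite[Section 3.2]{Wil25}, with blocks of length $\lceil t^{1-\eps}\rceil$. It associates an instance of \TE{} with the input and with each guess $G\in\{-1,0,1\}^{O(t^\eps)}$ of how the heads move between blocks. The instance has constant fan-in, height $O(t^\eps)$, and values of $O(t^{1-\eps})$ bits. For exactly one $G$ the root's value differs from a special failure symbol, and that value contains the machine's verdict. Given $G$ and the name of a node, one can find the node's children and evaluate its function or leaf value in $O(t^{1-\eps}+t^\eps)$ space. This takes $\poly(t)$ time, since it consists of scanning $G$ and simulating one block of steps.

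Make the fan-in two by adding nodes that concatenate their children's values. This changes the height and the length of the values by constant factors. Let $w_v(x,y,z)$ indicate whether the function at $v$ maps $(y,z)$ to $x$. At a leaf, let $w_v(x)$ indicate whether $x$ is the leaf's value. At the root, also require that $x$ contain an accepting verdict. The sum over all $G$ of the values of these weighted instances is $1$ if the machine accepts, and $0$ otherwise.

The counting machine guesses $G$, and then runs the program of Theorem~\ref{thm:tree} with $b=O(t^{1-\eps})$ and $h=O(t^\eps)$. It takes $2^{O(t^\eps)}$ time and $O(t^{1-\eps/2}+t^\eps\log t)$ space. The first term dominates because $\eps<2/3$.
\end{proof}

\section{Discussion}\label{sec:disc}

The Cook--Mertz algorithm saves space by visiting each subtree many times. Our program visits each subtree once on any path, and saves space by summing over the orders in which the subtrees can be visited. We end with four questions about this second mechanism.

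\smallskip\noindent
{\bf Can the factor $\sqrt h$ be removed?} A bound of $O(b+h\log b)$, matching the deterministic case, would give branching programs of size $n^{O(\log\log n)}$ for $\VP$. Proposition~\ref{prop:exact} isolates a question about matrices whose positive answer would give $\VP=\VBP$.

\smallskip\noindent
{\bf Can the cancellation be avoided?} It would be interesting to put the context-free languages in nondeterministic space $O(\log^{2-\eps}n)$ for some $\eps>0$. The lower bound of~\cite{HY16} excludes a monotone version of Theorem~\ref{thm:main}. It does not exclude a Boolean algorithm that uses negation.

\smallskip\noindent
{\bf Does the method extend to networks with cycles?} Each edge of our tree independently chooses which of its endpoints is visited first. In a tree, every such set of choices is consistent with some order of the nodes. Around a cycle this fails. This is why we obtain nothing for general nondeterministic time, where a polynomial saving in space is open~\cite{BD26}.

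\smallskip\noindent
{\bf Is there a similar saving for formulas?} Converting a branching program into a formula also costs a logarithmic factor in the exponent, again because of a recursion of logarithmic depth. A uniform improvement of that step would improve Savitch's theorem. It would also bear on Williams's question of whether time $t$ can be simulated in alternating time $t^{1-\eps}$. Our registers do not seem to help there, because a formula would have to sum over their contents at every level.

\appendix

\section{Appendix: An Overview of Depth Reduction}\label{app}

We recall why Theorem~\ref{thm:vsbr} holds in the semi-unbounded form used above. The argument is that of~\cite{VSBR83}, presented along the lines of~\cite{Sap}.

Split every gate into its homogeneous components of degree at most $d$. Discard the zero components, and turn those of degree $0$ into coefficients. This gives a circuit with $O(sd^2)$ gates, each with a degree between $1$ and $d$. Every gate is a variable, a linear combination of at most two gates of its own degree, or a product $g=g_L\cdot g_R$ with $\deg g_L\le\deg g_R$. The original polynomial is a constant plus a sum of at most $d$ gates.

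Let $P_g$ be the polynomial computed at $g$. For gates $g$ and $v$, define $Q_{g,v}$ as follows. If $g=v$, it is $1$. Otherwise, it is $0$ when $g$ is a variable, it is the corresponding linear combination when $g$ is a sum, and it is $P_{g_L}Q_{g_R,v}$ when $g$ is a product. Then $Q_{g,v}$ is homogeneous of degree $\deg g-\deg v$, and it is zero if that number is negative.

For $m\ge2$, let $F_m$ be the set of product gates of degree at least $m$ whose two inputs have degree less than $m$. Whenever $\deg g\ge m>\deg v$,
\begin{equation}\label{eq:frontier}
P_g=\sum_{f\in F_m}Q_{g,f}\,P_{f_L}\,P_{f_R},
\qquad\qquad
Q_{g,v}=\sum_{f\in F_m}Q_{g,f}\,P_{f_L}\,Q_{f_R,v}.
\end{equation}
Both formulas follow by induction on $g$. Sum gates are handled by linearity. For a product gate with $\deg g_R\ge m$, multiply the formulas for $g_R$ by $P_{g_L}$. Any other product gate of degree at least $m$ lies in $F_m$, and then only the term $f=g$ survives.

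If $P_g$ has degree $D\ge2$, use the first formula with $m=\lfloor D/2\rfloor+1$. All three factors in a nonzero term have degree at most $D/2$. If $Q_{g,v}$ has degree $D\ge2$, use the second formula with $m=\deg v+\lfloor D/2\rfloor+1$. In a nonzero term, the two outer factors have degree at most $D/2$, and $P_{f_L}$ has degree at most $D$. Unless $P_{f_L}$ is linear, expand it once more by the first formula.

So each of the $\poly(s,d)$ polynomials $P_g$ and $Q_{g,v}$ of degree $D\ge2$ is a sum of $\poly(s,d)$ products of at most five such polynomials of degree at most $D/2$. Those of degree at most $1$ are affine linear forms, and need only one sum gate each. Together they form a semi-unbounded circuit of size $\poly(s,d)$ and depth $O(\log d)$.

\end{document}
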